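\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{conjecture}[lemma]{Conjecture}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\def\gfr{\mathfrak g}
\def\pfr{\mathfrak p}
\def\ufr{\mathfrak u}
\def\hfr{\mathfrak h}
\def\mfr{\mathfrak m}
\def\slfr{\mathfrak{sl}}
\def\NN{\mathbb N}
\def\ZZ{\mathbb Z}
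\def\QQ{\mathbb Q}
\def\Pscr{\mathcal P}
\def\Uscr{\mathcal U}
\def\Oscr{\mathcal O}

\title[The Frobenius morphism beyond rank one]{The Frobenius morphism in invariant theory beyond rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Raedschelders, \v Spenko and Van den Bergh conjectured that every ring of invariants of a reductive group in characteristic zero has finite F-representation type (FFRT) modulo large primes. We determine the groups for which this is true: all invariant rings of $G$ have FFRT if and only if $G$ has semisimple rank at most one. In particular the conjecture fails for $\SL_3$, for $\SL_2\times\SL_2$, and for every simple group not of type $A_1$. The obstruction is a cross-ratio, which we find in the homology of the Frobenius kernels of $G$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Setting the scene}
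Let $R=k\oplus R_1\oplus\cdots$ be a reduced finitely generated graded algebra over an algebraically closed field of characteristic $p>0$. Much of what is known about the singularities of $R$ comes from the modules $R^{1/p^e}$. Their ranks grow exponentially with $e$, so one would like them to be assembled from a fixed stock of pieces. Smith and Van den Bergh \cite{SVdB} isolated this property in their work on differential operators on invariant rings.

\begin{definition}\label{def:ffrt}
The ring $R$ has \emph{finite F-representation type} (FFRT) if, up to isomorphism and shift, only finitely many indecomposable graded modules are summands of some $R^{1/p^e}$.

Let $R$ instead be a graded domain of the same kind in characteristic zero. A \emph{model} of $R$ is a flat finitely generated graded form of $R$ over a finitely generated subring of the ground field. Its \emph{reductions} are its geometric fibres of positive characteristic. Following \cite{RSV2}, $R$ has FFRT if it has a model all of whose reductions have FFRT. We say that $R$ \emph{strongly fails} FFRT if it has a model none of whose reductions has FFRT.
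\end{definition}

Any two models agree over a larger base, so the last two properties exclude each other.

Invariant rings of linearly reductive groups have FFRT \cite{SVdB}. A connected reductive group which is not a torus is not linearly reductive in characteristic $p$, so it is not covered by that result. Raedschelders, \v Spenko and Van den Bergh \cite{RSV1,RSV2} found all Frobenius summands of the Pl\"ucker ring of $\operatorname{Gr}(2,n)$, a ring of $\SL_2$-invariants, and deduced FFRT for $p\ge\max\{n-2,3\}$. See \cite{Lyle} for the multiplicities of the summands. They proposed the following general statement.

\begin{conjecture}\cite[Conjecture 1.3]{RSV2}\label{conj}
In characteristic zero, $k[W]^G$ has FFRT for every reductive group $G$ and every finite dimensional representation $W$.
\end{conjecture}

\subsection{The main result}
We decide Conjecture \ref{conj} for each group. Reductive groups need not be connected, and the semisimple rank is that of the identity component.

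\begin{theorem}(\S\ref{sec:proofs})\label{thm:main}
Let $G$ be a reductive group over an algebraically closed field $k$ of characteristic zero.
\begin{enumerate}
\item If $G$ has semisimple rank at most one, then $k[W]^G$ has FFRT for every representation $W$.
\item If $G$ has semisimple rank at least two, then there is a representation $W_G$ such that $k[W]^G$ strongly fails FFRT for every $W$ containing $W_G$.
\end{enumerate}
\end{theorem}

Part (1) follows quickly from \cite{RSV2} by the classical device of factoring binary forms into linear forms. The substance of the theorem is (2), which says that the positive result of \cite{RSV2} already reaches the largest class of groups possible. Luna's slice theorem reduces (2) to two groups, for which the examples are explicit.

Let $V$ have dimension $r\in\{2,3\}$, and let $\Pscr_{i,j}$ be the space of polynomials of bidegree $(i,j)$ on $V\times V^*$. Define a group $G$ and representations $X$, $Z$ as follows:
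\begin{equation}\label{eq:table}
\begin{array}{c|c|c}
 & r=2 & r=3\\ \hline
G & \PGL(V)\times\PGL(V^*) & \PGL(V)\\
X & \Pscr_{10,8}\oplus\Pscr_{2,0}\oplus\Hom(\slfr(V),\slfr(V^*)) & \Pscr_{18,15}\oplus\Pscr_{3,0}\oplus\slfr(V)\\
Z & \End(V)\oplus\End(V^*) & \End(V)
\end{array}
\end{equation}
The simply connected cover of $G$ acts in the obvious way, and its centre acts trivially.

\begin{theorem}(\S\ref{sec:proofs})\label{thm:explicit}
Let $G,X,Z$ be as in \eqref{eq:table} and put $W=X\oplus Z^{\oplus m}$ with $m\ge\dim X+5$. In characteristic $p\ge67$ the ring $k[W]^G$ does not have FFRT. In characteristic zero it strongly fails FFRT.
\end{theorem}

We have not tried to make these representations small. Our method gives no information on the Pl\"ucker rings of the higher Grassmannians.

\subsubsection{Proof sketch}
We never decompose $R^{1/p^e}$. Let $G_e$ be the $e$-th Frobenius kernel. The many copies of $Z$ ensure that FFRT for $k[W]^G$ forces the modules $H_{r-1}(G_e,k[X])$ to have finitely many summands as well (\S\ref{sec:homology}).

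We then grade $k[X]$ so that the variables of degree zero are the coefficients of a binary form $f$. After localizing at a suitable $f$, the lowest graded piece of the homology can be computed for all $e$ at once (\S\ref{sec:classes}). Each root of $f$ of multiplicity $r$ gives a point of $X$ with a unipotent stabilizer, and the classes which vanish near that point form a submodule of the lowest piece (\S\ref{sec:ranktwo}). These submodules determine an operator whose eigenvalue is $\tau^{1/p^{e-1}}$, where $\tau$ is a cross-ratio of the roots. Finitely many summands allow only finitely many eigenvalues, which is a contradiction for transcendental $\tau$.

\subsection{Earlier work}
The link between Frobenius summands and the cohomology of Frobenius kernels is due to \cite{RSV1,RSV2}. There the summands are computed from the cohomology, and we use the link in the opposite direction.

The idea that the $p$-power roots of a parameter obstruct FFRT appears in Shibuta's one-dimensional examples \cite{Shibuta}. It also appears in the work of Hashimoto and Singh \cite{HS}, who found a group of order $9$ over $\overline{\mathbb F_3(t)}$ whose invariants lack FFRT. We follow them in passing to a congruence class of degrees and taking its lowest piece. In both papers the parameter belongs to the ground field. Here it is a function on the representation, and the examples are defined over the prime field. A varying cross-ratio also underlies Katzman's example \cite{Katzman} on associated primes of Frobenius powers. For other rings without FFRT, see \cite{Mallory}, and \cite{SS} together with \cite{TT}.

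\section{Notation and conventions}\label{sec:notation}
Until \S\ref{sec:proofs}, $k$ is algebraically closed of characteristic $p>0$, and $q=p^e$. If $M$ is a module or a complex over $B^q$, then ${}^eM$ denotes $M$ with $b\in B$ acting as $b^q$, and with all internal degrees divided by $q$.

If $G_e$ acts on a $k$-algebra $B$ then it fixes $B^q$. Hence
$H_i(G_e,B)=\Tor_i^{\Dist(G_e)}(k,B)$
is a $B^q$-module. We use the following standard facts on finite group schemes \cite[I.3, I.5, I.8, II.3]{Jantzen}.
\begin{enumerate}
\item Projective and injective modules coincide. They are preserved by induction, restriction and tensor product with any module.
\item If $\Gamma$ acts freely on $\Spec B$, then $B$ is a projective $\Gamma$-module, and every equivariant $B$-module is generated by its invariants. For infinitesimal $\Gamma$, freeness can be checked on Lie algebras.
\item Frobenius kernels of reductive groups and of $\mathbb G_a^d$ are unimodular. For unimodular $\Gamma$ the integral gives a \emph{norm} $N_\Gamma:M_\Gamma\to M^\Gamma$, which is bijective if $M$ is projective.
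\item If $\Gamma'\subset\Gamma$ are both unimodular, then $k[\Gamma/\Gamma']\cong\Dist(\Gamma)\otimes_{\Dist(\Gamma')}k$. Hence $H_*(\Gamma,k[\Gamma/\Gamma']\otimes-)\cong H_*(\Gamma',-)$.
\end{enumerate}

\section{Preliminaries}
\subsection{Sequences of finite type}
For an object $N$ of an additive category, $\add N$ is the class of retracts of finite sums of copies of $N$. A sequence $(M_e)_e$ is \emph{of finite type} if all $M_e$ lie in $\add N$ for a single $N$. Our categories will consist of finitely generated modules, bounded complexes of these, or the systems of \S\ref{sec:systems}. Additive functors preserve finite type.

\begin{lemma}\label{lem:local}
Let $R=k\oplus R_1\oplus\cdots$ be finitely generated and let $M_e$ be finitely generated $\QQ$-graded $R$-modules. The following are equivalent.
\begin{enumerate}
\item The $M_e$ have finitely many indecomposable graded summands up to shift.
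\item As ungraded modules, all $M_e$ lie in $\add\bigoplus_{i\le e_0}M_i$ for some $e_0$.
\item The sequence $(M_e)_e$ of ungraded modules is of finite type.
\item The sequence of completions at $R_{>0}$ is of finite type.
\end{enumerate}
\end{lemma}
\begin{proof}
Clearly (1)$\Rightarrow$(2)$\Rightarrow$(3)$\Rightarrow$(4). Assume (4). By Krull--Schmidt over $\hat R$, there is $N=\bigoplus_{i\le e_0}M_i$ with $\hat M_e\in\add\hat N$ for all $e$. The maps which factor through $\add N$ form a homogeneous ideal of $\End_R(M_e)$. The quotient by this ideal has zero completion, so it is zero. Thus $M_e$ is a graded summand of a sum of shifts of $N$, and graded Krull--Schmidt gives (1).
\end{proof}

In particular FFRT depends only on the completion of $R$; compare \cite[\S2]{HS}. The next lemma lets us pass to lowest graded pieces.

\begin{lemma}\label{lem:lowest}
Let $B$ be a regular noetherian $\NN$-graded ring of finite dimension. Let $N$ and $M_e$ be bounded complexes of finitely generated $\QQ$-graded $B$-modules, with $M_e$ in internal degrees $\ge0$. Assume $M_e\in\add N$ in the ungraded derived category. Then there is a finite set $\Sigma\subset\QQ$ such that, in the graded derived category, each $M_e$ is a retract of a finite sum of shifts $N(a)$, with $a\in\Sigma$ or $N(a)_0=0$.
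\end{lemma}
\begin{proof}
Taking homogeneous components, we write the identity of $M_e$ as a finite sum of graded compositions $M_e\to N(a)\to M_e$. Now $N$ is quasi-isomorphic to a bounded complex of graded projectives generated in degrees $\le a_0$, for some $a_0$. Hence every graded map $N(a)\to M_e$ with $a>a_0$ vanishes. Only finitely many $a\le a_0$ have $N_a\ne0$.
\end{proof}

\subsection{Systems of submodules}\label{sec:systems}
Fix a noetherian ring $A$ and $n\ge5$. A \emph{system} is a finitely generated $A$-module $T$ with submodules $T_1,\dots,T_n$. Morphisms are linear maps respecting the submodules. Put
\[
T'_j=T_j\cap T_5\cap\dots\cap T_n\qquad(1\le j\le4).
\]
For $u,u'\in T'_1$ we write $u\leadsto u'$ if there is $w\in T'_2$ with $u+w\in T'_3$ and $u'+w\in T'_4$. A \emph{chain} is an infinite sequence $u_0\leadsto u_1\leadsto\cdots$. Chains form an $A$-module, and morphisms send chains to chains.

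\begin{lemma}\label{lem:CH}
Given a sequence of systems of finite type, there is a monic polynomial $\chi=\sum_j\chi_js^j\in A[s]$ with the following property. In each system of the sequence, every element which starts a chain also starts a chain with $\sum_j\chi_ju_j=0$.
\end{lemma}
\begin{proof}
For fixed $\chi$ the property passes to direct sums and retracts, so it suffices to treat one system. The elements which start a chain form a submodule. Let $x=(x_1,\dots,x_l)^t$ be a column of generators. There is a matrix $C$ over $A$ with $x_i\leadsto(Cx)_i$. For every row vector $\lambda$, the sequence $(\lambda C^jx)_j$ is a chain starting at $\lambda x$. Take for $\chi$ the characteristic polynomial of $C$.
\end{proof}

\section{Frobenius summands versus homology of Frobenius kernels}\label{sec:homology}

\begin{proposition}\label{prop:homology}
Let $G$ be connected semisimple, let $W=X\oplus X'$ be a sum of representations, and let $d\ge0$. Let $W^\circ\subset W$ be a $G$-stable open subset whose complement has codimension $c\ge\dim X+d+2$. Assume that $\pi:W^\circ\to\Spec R$ is a principal $G$-bundle over an open subset of $\Spec R$, and that $R$ has FFRT. Then the sequence of $k[X]$-modules ${}^eH_d(G_e,k[X])$ is of finite type.
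\end{proposition}
\begin{proof}
Let $C_e={}^eR\Gamma(G_e,k[W])$, computed by the Hochschild complex. This is a complex of finitely generated free $k[W]$-modules in degrees $\ge0$. Its local cohomology along $W-W^\circ$ therefore vanishes in degrees $<c$.

On $W^\circ$ the group $G_e$ acts freely, so there $C_e$ has cohomology only in degree zero. Moreover the natural map $\pi^*({}^eR)\to{}^e(\Oscr_{W^\circ}^{G_e})$ is an isomorphism, as one sees on an \'etale cover which trivializes $\pi$. Hence
\[
D_e:=\tau_{\le c-2}C_e\cong\tau_{\le c-2}R\Gamma\bigl(W^\circ,\pi^*({}^eR)\bigr).
\]
The right hand side is an additive functor of ${}^eR$. By Lemma \ref{lem:local}, all $D_e$ lie in $\add\bigoplus_{i\le e_0}D_i$ for some $e_0$.

Grade $k[W]$ by the degree in $X'$. The degree zero part of $C_e$ is $C'_e={}^eR\Gamma(G_e,k[X])$. By Lemma \ref{lem:lowest}, the sequence $\tau_{\le c-2}C'_e$ is of finite type in the bounded derived category of finitely generated $k[X]$-modules.

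Finally apply $\RHom_{k[X]}(-,k[X])$. Since $G$ preserves a volume form on $X$, the Frobenius trace gives a $G_e$-equivariant isomorphism
\[
\Hom_{k[X]^q}(k[X],k[X]^q)\cong k[X].
\]
So the dual of $C'_e$ is the bar complex, and its cohomology in degree $-d$ is ${}^eH_d(G_e,k[X])$. The dual of $\tau_{\ge c-1}C'_e$ has cohomology only in degrees $\le\dim X-c+1<-d$. Thus ${}^eH_d(G_e,k[X])$ is also the cohomology in degree $-d$ of the dual of $\tau_{\le c-2}C'_e$.
\end{proof}

\section{The homology computations}\label{sec:classes}
In this section $G$ is connected reductive, with a cocharacter which grades its Lie algebra as $\gfr=\gfr_{-1}\oplus\gfr_0\oplus\gfr_1$. Let $U^-$, $L$, $U$ be the corresponding subgroups. Put
\[
P=LU^-,\qquad\pfr=\gfr_{-1}\oplus\gfr_0,\qquad\ufr=\gfr_1,\qquad d=\dim\ufr,\qquad\Gamma_e=G_1P_e.
\]
Then $U\cong\mathbb G_a^d$. We assume $0<d<p$. The cocharacter grades $\Dist(G_e)$, and a \emph{graded $G_e$-module} is a graded module over this algebra.

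\subsection{Construction of classes}
We have $G_e/P_e\cong U_e=\Spec k[x_1,\dots,x_d]/(x_1^q,\dots,x_d^q)$. Let $\Omega_e$ be the de Rham complex of this scheme. It is a complex of $G_e$-modules with
\[
\Omega^i_e=\Ind_{P_e}^{G_e}\wedge^i(\gfr/\pfr)^*,\qquad H^0(\Omega_e)=k[G_e/\Gamma_e].
\]
Let $\tr:\Omega_e^d\to k$ take the coefficient of $(x_1\cdots x_d)^{q-1}dx_1\wedge\dots\wedge dx_d$. This is the fibre of the iterated Cartier operator of $G/P$ at the base point. So it defines a map of complexes of $G_e$-modules $\Omega_e[d]\to k$.

Let $M$ be a $G_e$-module which is projective over $P_e$. Then the modules $M\otimes\Omega^i_e$ are projective over $G_e$, and the norm gives
\[
H_d(G_e,M\otimes\Omega_e[d])=H^0\bigl((M\otimes\Omega_e)_{G_e}\bigr)\cong H^0\bigl((M\otimes\Omega_e)^{G_e}\bigr)=M^{\Gamma_e}.
\]
Thus $\tr$ induces a map, natural in $M$,
\begin{equation}\label{eq:class}
[-]_e:M^{\Gamma_e}\longrightarrow H_d(G_e,M).
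\end{equation}

\subsection{The lowest degree}
\begin{proposition}\label{prop:lowest}
Let $M$ be a graded $G_e$-module which is projective over $P_e$ and lives in degrees $\ge l$. Then $H_d(G_e,M)$ lives in degrees $\ge l+qd$, and \eqref{eq:class} induces an isomorphism $(M^{\Gamma_e})_l\cong H_d(G_e,M)_{l+qd}$.
\end{proposition}
\begin{proof}
We first show that every $H_j(G_e,M)$ lives in degrees $\ge l+(q-1)d$. The module $H_0(G_e,M)$ is a quotient of $M_{U^-_e}$. The norm of $U_e^-$ embeds the latter in $M$ and lowers degrees by $(q-1)d$. This settles $j=0$. For $j>0$ we use induction and the sequence
\[
0\to M'\to\Dist(G_e)\otimes_{\Dist(P_e)}M\to M\to0.
\]
The middle term is projective over $G_e$ and lives in degrees $\ge l$. So $M'$ satisfies the hypotheses on $M$, and $H_j(G_e,M)$ embeds in $H_{j-1}(G_e,M')$.

Now $x_i$ and $dx_i$ have degree $-1$. Raise the degrees of $\Omega_e$ by $qd$, so that $\tr$ has degree zero. In one variable the de Rham cohomology is spanned by the $x^{pj}$ and the $x^{pj-1}dx$. Hence the cohomology of $\Omega_e$ lives in degrees $0,p,2p,\dots$, and $\tr$ maps its degree zero part isomorphically to $k$. So the cohomology of the cone of $\tr$ lives in degrees $\ge p$. By the first paragraph, $H_*(G_e,M\otimes\operatorname{cone}(\tr))$ lives in degrees
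\[
\ge l+p+(q-1)d>l+qd.
\]
Therefore \eqref{eq:class}, which raises degrees by $qd$, is bijective onto the degrees $\le l+qd$.
\end{proof}

\subsection{Supports}
Let $B$ be a localization of a smooth $k$-algebra, with an action of $G_e$ such that $P_e$ acts freely on $\Spec B$. Then \eqref{eq:class} is defined for $M=B$ and is $B^q$-linear. We say that a class in $H_d(G_e,B)$ \emph{vanishes near} $\eta\in\Spec B$ if it is zero in the localization ${}^eH_d(G_e,B)_\eta$.

\begin{proposition}\label{prop:nonvanishing}
Let $\eta\in\Spec B$ have residue field $\kappa$. Let $H\cong\mathbb G_a^d$ be a subgroup of $G_\kappa$ whose Lie algebra is complementary to $\pfr_\kappa$, and assume that $H_e$ fixes $\eta$. If $\psi\in B^{\Gamma_e}$ and $\psi(\eta)\ne0$, then $[\psi]_e$ does not vanish near $\eta$.
\end{proposition}
\begin{proof}
We work over $\kappa$. Multiplication $H_e\times P_e\to G_e$ is an isomorphism. Restriction to the orbit of $\eta$ is a $G_e$-equivariant map $B\to\kappa[G_e/H_e]$ which factors through $B_\eta$. As $P_e$ acts simply transitively on $G_e/H_e$, the target is projective over $P_e$, and $\psi$ maps to the constant $\psi(\eta)$. By naturality and fact (4) of \S\ref{sec:notation}, it suffices to show that
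\[
\tr:\kappa=H_d(H_e,\Omega_e[d])\longrightarrow H_d(H_e,\kappa)
\]
is nonzero.

Here $\Omega_e$ is the de Rham complex of $H_e$ with the translation action, and $\tr$ spans the invariant functionals on $\Omega_e^d$. By the K\"unneth formula we may assume $d=1$. Then $\Omega_e[1]$ is the complex $\Dist(H_e)\xrightarrow{\partial}\Dist(H_e)$, where $\partial$ spans the Lie algebra, and $\tr$ is the augmentation. The image of our map is spanned by the class of $\partial$ in $H_1(H_e,\kappa)=I/I^2$, with $I$ the augmentation ideal. This class is nonzero.
\end{proof}

We view the elements of $\gfr$ as derivations of $B$. Let $J\subset B$ be the ideal generated by all $\omega(\xi)$, where $\xi\in\gfr$ and where $\omega\in\Omega^1_B$ satisfies $\omega(\pfr)=0$. Since $P_1$ acts freely, $\Omega^1_B\to\pfr^*\otimes B$ is surjective. So modulo $J$ every $\xi\in\gfr$ acts as some element of $\pfr\otimes B/J$. In other words, $J$ defines the locus where the stabilizer in $\gfr$ has dimension $d$.

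\begin{proposition}\label{prop:vanishing}
Let $\varphi\in B$ with $\varphi^p\in B^{\Gamma_e}$. If $\varphi\in JB_\eta$, then $[\varphi^p]_e$ vanishes near $\eta$.
\end{proposition}

We treat the first Frobenius kernel separately.

\begin{lemma}\label{lem:first}
If $\varphi\in J$, then $\varphi^p$ annihilates the image of $[-]_1$.
\end{lemma}
\begin{proof}
We may assume $\varphi=\omega(\xi)$ with $\omega(\pfr)=0$. For $\zeta\in\gfr$ put $z_\zeta=\zeta^p-\zeta^{[p]}$, a central element of $U(\gfr)$. Consider the Hopf algebra
\[
\Uscr=U(\gfr)/(z_\zeta:\zeta\in\pfr)=U(\ufr)\otimes\Dist(P_1).
\]
The relative Chevalley--Eilenberg complex $K=\Uscr\otimes_{\Dist(P_1)}\wedge^\bullet(\gfr/\pfr)$ resolves $k$, since over $U(\ufr)$ it is the Koszul complex. As $B$ is projective over $P_1$, the complex $Q=K\otimes B$ is a projective resolution of $B$ over $\Uscr$, of length $d$. Write $\partial$ for its differential.

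Let a bar denote reduction modulo all $z_\zeta$. The complex $\bar K$ is the linear dual of $\Omega_1$. The pairing $\tr(\alpha\wedge\beta)$ identifies it with $\Omega_1[d]$, and identifies its augmentation with $\tr$. Hence $[-]_1$ is the map
\begin{equation}\label{eq:classone}
H_d(k\otimes_\Uscr Q)=H_d(G_1,\bar Q)\longrightarrow H_d(G_1,B)
\end{equation}
induced by $\bar Q\to B$.

Write $\omega=\sum_ic_i\,df_i$, and consider the closed form $\alpha=\sum_ic_i^pf_i^{p-1}df_i$. Let $\zeta\in\gfr$ act on $E=B[\epsilon]/(\epsilon^2)$ as $\zeta+\epsilon\alpha(\zeta)$. We use Hochschild's identity (see \cite[\S7.1]{Katz})
\[
\zeta^{p-1}(f^{p-1}\zeta f)=f^{p-1}\zeta^pf-(\zeta f)^p.
\]
It shows that $z_\zeta$ acts on $E$ as $-\epsilon\,\omega(\zeta)^p$. So $E$ is an extension of $B$ by $B$ over $\Uscr$, on which $z_\xi$ acts as $-\epsilon\varphi^p$.

Lift $Q_0\to B$ to $\sigma:Q_0\to E$. Then lift $\sigma\partial:Q_1\to\epsilon B\cong B$ to a $\Uscr$-linear map $a:Q\to Q$ of homological degree $-1$ with $a\partial+\partial a=0$. As $z_\xi$ annihilates $B$, there is also a $\Uscr$-linear homotopy $h$ with $h\partial+\partial h=z_\xi$. Now $ah+ha$ is a chain map. On $Q_0$ its composition with the augmentation is $\sigma\partial h=z_\xi\sigma$. So it lifts the endomorphism $-\varphi^p$ of $B$, and is homotopic to multiplication by $-\varphi^p$.

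Let $x\in H_d(k\otimes_\Uscr Q)$. Since $Q_{d+1}=0$, we get $-\varphi^px=h(ax)$. But $h$ induces a chain map $\bar Q[1]\to\bar Q$, and its composition with $\bar Q\to B$ is zero for degree reasons. Thus \eqref{eq:classone} annihilates $\varphi^px$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vanishing}]
Multiplying $\varphi$ by $s^{q/p}$, for a suitable $s$ with $s(\eta)\neq0$, we may assume $\varphi\in J$. Put $\bar G=G_e/G_1$ and $\delta=(x_1\cdots x_d)^{q-p}\in k[G_e/\Gamma_e]$. Multiplication by $\delta$ is a $G_1$-equivariant chain map $\Omega_1\to\Omega_e$ which commutes with $\tr$. We scale the norms so that $N_{G_e}=N_{\bar G}N_{G_1}$. Then $H_d(G_1,B)\to H_d(G_e,B)$ sends $[b]_1$ to $[\nu(b)]_e$, where
\[
\nu:B^{G_1}\to\bigl(B^{G_1}\otimes k[G_e/\Gamma_e]\bigr)^{\bar G}=B^{\Gamma_e},\qquad\nu(b)=N_{\bar G}(b\otimes\delta).
\]
The last identification is evaluation at the base point. The ideal of that point annihilates $\delta$, so $\nu$ is $B^{\Gamma_e}$-linear.

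The element $\delta$ generates $k[G_e/\Gamma_e]$ as a $\bar G$-module. Hence $B^p\otimes\delta$ surjects onto the coinvariants of $B^p\otimes k[G_e/\Gamma_e]$. This $\bar G$-module is projective, because $P_e/P_1$ acts freely on $\Spec B^p$. Therefore $\nu(b)=1$ for some $b\in B^p$. It follows that $[\varphi^p]_e$ is the image of $\varphi^p[b]_1$, which is zero by Lemma \ref{lem:first}.
\end{proof}

\section{The two groups of rank two}\label{sec:ranktwo}
In this section $p\ge67$, and $G$ and $X$ are as in \eqref{eq:table}. We prove the following.

\begin{theorem}\label{thm:infinite}
The sequence of $k[X]$-modules ${}^eH_{r-1}(G_e,k[X])$ is not of finite type.
\end{theorem}

\subsection{Notation}
Put
\[
d=r-1,\qquad n=r+3,\qquad a=rn,\qquad b=a-r.
\]
A point of $X$ is a triple $(\Phi,\Theta,\gamma)$ with $\Phi\in\Pscr_{a,b}$ and $\Theta\in\Pscr_{r,0}$. Let $v_1,\dots,v_r$ and $w_1,\dots,w_r$ be dual coordinates on $V$ and $V^*$. We apply \S\ref{sec:classes} with the cocharacter of the diagonal torus for which $\ufr$ is spanned by
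\[
w_2\partial_{w_1}\quad(r=2),\qquad\qquad v_j\partial_{v_3}-w_3\partial_{w_j},\ \ j=1,2\quad(r=3).
\]
Then $\gfr_0=\slfr_2\oplus k$, where $\slfr_2$ acts on $v_1,v_2$ in the standard way.

The \emph{depth} of a weight vector in one of the three summands of $X$ is the largest weight of the cocharacter on that summand, minus the weight of the vector. For a monomial it is the total degree in the variables other than $v_1,v_2,w_r$. We grade $k[X]$ as follows: a coordinate of depth $j$ has degree $j$ if it belongs to $\Phi$, and degree $j+1$ if it belongs to $\Theta$ or $\gamma$. This makes $k[X]$ a graded $G_e$-module.

Let $Y$ and $Y'$ be the spaces of binary forms in $v_1,v_2$ of degrees $a$ and $r$. Put $w_r=1$, and put all variables other than $v_1,v_2,w_r$ equal to zero. Then $\Phi$ and $\Theta$ become forms
\[
f\in Y,\qquad g\in Y'.
\]
In particular $k[X]_0=k[Y]$.

Let $\tilde Y$ be the variety of tuples $(f,[g_1],\dots,[g_n])$, where the $g_i\in Y'$ are pairwise coprime and $f$ is a nonzero scalar multiple of $g_1\cdots g_n$. The map $\tilde Y\to Y$ is \'etale and $L$-equivariant. Put $\kappa=k(t_1,\dots,t_n)$ and $\ell_i=v_1-t_iv_2$. Let $(A,\mfr)$ be the local ring of $\tilde Y$ at the point
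\[
g_i=\ell_i^r,\qquad f=\ell_1^r\cdots\ell_n^r.
\]
Its residue field is $\kappa$. We normalize $g_i\in A\otimes Y'$ to be monic in $v_1$. Finally put
\[
B=A\otimes_{k[Y]}k[X].
\]
This is a graded polynomial ring over $B_0=A$. It is a localization of an \'etale $k[X]$-algebra, so the action of $G_e$ extends uniquely to it. Moreover $B=B^q\otimes_{k[X]^q}k[X]$, and hence
\begin{equation}\label{eq:basechange}
{}^eH_d(G_e,B)=B\otimes_{k[X]}{}^eH_d(G_e,k[X]).
\end{equation}

\begin{lemma}\label{lem:free}
The group $P_e$ acts freely on $\Spec B$, and $L_e$ acts freely on $\Spec A$.
\end{lemma}
\begin{proof}
The non-free locus is defined by a homogeneous ideal. So it suffices to show that no nonzero element of $\pfr$ annihilates $\ell_1^r\cdots\ell_n^rw_r^b$. We may treat $\gfr_0$ and $\gfr_{-1}$ separately.

An element of $\slfr_2$ which preserves the line through this polynomial preserves each line $\kappa\ell_i$, and is therefore zero. A generator of the centre of $\gfr_0$ acts on the polynomial by $b=8$ if $r=2$, and by $a+2b=48$ if $r=3$. A nonzero element of $\gfr_{-1}$ produces a nonzero term in $w_jw_r^{b-1}$ for some $j<r$.
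\end{proof}

\subsection{The lowest piece}
For $e\ge2$ let $M^e\subset B$ be the span of the elements whose degree in $\Theta$ is congruent to $p$ modulo $q$. It is a direct summand of $B$ as a graded $(G_e,B^q)$-module. It lives in degrees $\ge p$, and $M^e_p=A\otimes\Sym^p(Y'^*)$. We view $\varphi\in A\otimes Y'^*$ as the element $\varphi(g)$ of $B$. Put
\[
T^e=(A\otimes Y'^*)^{L_{e-1}},
\]
and make it an $A$-module by letting $c\in A$ act as multiplication by $c^{q/p}$.

\begin{lemma}\label{lem:T}
The map $\varphi\mapsto[\varphi^p]_e$ is an isomorphism of $A$-modules from $T^e$ onto the lowest graded piece of ${}^eH_d(G_e,M^e)$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:lowest}, we must show that the $\Gamma_e$-invariants in $M^e_p$ are the $p$-th powers of the elements of $T^e$.

Let $\psi\in M_p^e$ be annihilated by $\gfr$, and let $z_0,\dots,z_a$ be the coefficients of $f$. Let $\xi$ be the basis element of $\ufr$ which involves $w_r\partial_{w_1}$. It maps the depth one part of $\Pscr_{a,b}$ onto the depth zero part. So the $\xi(z_j)$ are linearly independent linear forms in the depth one coordinates of $\Phi$. The part of $\xi\psi$ which involves these coordinates is $\sum_j\xi(z_j)\,\partial\psi/\partial z_j$. Hence all $\partial\psi/\partial z_j$ vanish.

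It follows that $\psi$ is annihilated by $\slfr_2$ acting on $Y'$ alone. It is also annihilated by the Euler field of $Y'$, since it has degree $p$. As $r\le3$, these vector fields span the tangent space of $Y'$ at a general point. So $d\psi=0$, and $\psi=\varphi^p$ with $\varphi\in A\otimes Y'^*$.

Conversely, such a $p$-th power is fixed by $G_1$. It is fixed by $U_e^-$ for degree reasons. It is fixed by $L_e$ if and only if $\varphi$ is fixed by $L_{e-1}$.
\end{proof}

\subsection{The points attached to the roots}
For an endomorphism $y$ of $V$, over any $k$-algebra, put
\[
c_y=\det(v,yv,\dots,y^{r-1}v),\qquad m_j=\langle w,y^jv\rangle\quad(0\le j<r).
\]
These are polynomials of bidegrees $(r,0)$ and $(1,1)$. Let $\hfr_y$ be the Lie algebra of traceless polynomials in $y$. It acts on $V\times V^*$ by $z\mapsto(z,-z^t)$, and it annihilates $c_y$ and the $m_j$.

\begin{lemma}\label{lem:centralizer}
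Let $\Lambda$ be a local $k$-algebra, and let $y\in\End(V)\otimes\Lambda$ reduce to a regular nilpotent element. For $j\le b$, the elements of $\Pscr_{r+j,j}\otimes\Lambda$ annihilated by $\hfr_y$ are the products of $c_y$ with the forms of degree $j$ in $m_0,\dots,m_{r-1}$.
\end{lemma}
\begin{proof}
First let $\Lambda$ be a field, which we may take to be algebraically closed. For $z\in\hfr_y$, the action of $\exp(sz)$ on $\Pscr_{r+j,j}$ is polynomial in $s$, of degree at most $(r-1)(r+2j)\le66<p$. So a polynomial $\Phi$ annihilated by $\hfr_y$ is fixed by $\exp(\hfr_y)=1+y\Lambda[y]$.

In view of the bidegrees, $\Phi/c_y$ is then fixed by the whole group $\Lambda[y]^\times$. This group acts transitively on the cyclic vectors of $y$. So $\Phi$ is determined by its restriction to $\{v^0\}\times V^*$, for one cyclic vector $v^0$. There the $m_i$ restrict to linear coordinates. Hence the products of $c_y$ with the monomials of degree $j$ in the $m_i$ form a basis of the annihilated subspace.

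For general $\Lambda$, these products therefore span a direct summand of $\Pscr_{r+j,j}\otimes\Lambda$. On a complement, the map given by the action of a basis of $\hfr_y$ is injective modulo the maximal ideal. So it is injective.
\end{proof}

For each $i$ we now construct a $\kappa$-point $\eta_i$ of $\Spec B$ over the closed point of $\Spec A$. After a change of coordinates by an element of $L(\kappa)$, we may assume $\ell_i=v_1$. Write $\ell_1^r\cdots\ell_n^r=v_1^rf'(v_1,v_2)$, and let $y(v_1,\dots,v_r)=(0,v_1,\dots,v_{r-1})$. Then
\[
c_y=v_1^r,\qquad m_{r-1}=v_1w_r,\qquad m_{r-2}=v_2w_r+v_1w_{r-1}.
\]
Define $\eta_i$ by
\[
\Phi=v_1^r\,f'(m_{r-1},m_{r-2}),\qquad\Theta=v_1^r,\qquad
\gamma=\begin{cases}(z\mapsto-z^t)&\text{if $r=2$,}\\ y&\text{if $r=3$.}\end{cases}
\]
At this point $f=\ell_1^r\cdots\ell_n^r$, as required, and $g=\ell_i^r$. The triple is fixed by $H=\exp(\hfr_y)\cong\mathbb G_a^d$, so $H_e$ fixes $\eta_i$. The basis $y,\dots,y^{r-1}$ of $\hfr_y$ projects to a basis of $\ufr$, so $\hfr_y$ is complementary to $\pfr_\kappa$.

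\begin{lemma}\label{lem:divides}
In the local ring $\Lambda=B_{\eta_i}/JB_{\eta_i}$, the form $g$ is a unit multiple of $g_i$.
\end{lemma}
\begin{proof}
By the definition of $J$, the tautological point $(\Phi,\Theta,\gamma)\in X(\Lambda)$ is annihilated by a complement $\hfr$ of $\pfr\otimes\Lambda$ in $\gfr\otimes\Lambda$. By Lemma \ref{lem:free}, $\hfr$ reduces to the Lie algebra of $H$.

Let $r=3$. Then $\gamma$ has a cyclic vector, so its centralizer in $\gfr\otimes\Lambda$ is the rank two summand $\hfr_\gamma$. Hence $\hfr=\hfr_\gamma$.

Let $r=2$. Then $\hfr$ is spanned by a pair $(y,y')$ of traceless matrices, both of which reduce to regular nilpotents. The invertible map $\gamma$ intertwines $\operatorname{ad}y$ and $\operatorname{ad}y'$, so $\det y=\det y'$. Thus $y'$ and $-y^t$ have cyclic vectors and the same characteristic polynomial, and they are conjugate. After a linear change of the variables $w$ we have $\hfr=\hfr_y$.

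In both cases Lemma \ref{lem:centralizer} applies. It shows that $\Theta$ is a unit multiple of $c_y$ (with $y=\gamma$ if $r=3$), and that $c_y$ divides $\Phi$. So $\Theta$ divides $\Phi$, a statement which is not affected by the change of the variables $w$. Hence $g$ divides $f$, which is a unit multiple of $g_1\cdots g_n$. Since $g$ reduces to $\ell_i^r$, its leading coefficient is a unit, and so is its resultant with each $g_j$, $j\ne i$. Therefore $g$ divides $g_i$, and the two forms have the same degree.
\end{proof}

Let $T^e_i\subset T^e$ be the submodule of those $\varphi$ for which $[\varphi^p]_e$ vanishes near $\eta_i$.

\begin{proposition}\label{prop:sandwich}
For $e\ge2$ and $1\le i\le n$ we have
\[
\{\varphi\in T^e\mid\varphi(g_i)=0\}\ \subset\ T^e_i\ \subset\ \{\varphi\in T^e\mid\varphi(g_i)\in\mfr\}.
\]
\end{proposition}
\begin{proof}
If $\varphi(g_i)=0$, then $\varphi\in JB_{\eta_i}$ by Lemma \ref{lem:divides}, and Proposition \ref{prop:vanishing} applies. If $\varphi(g_i)\notin\mfr$, then $\varphi(\eta_i)\ne0$, and Proposition \ref{prop:nonvanishing} applies.
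\end{proof}

\subsection{Proof of Theorem \ref{thm:infinite}}
Assume that the sequence is of finite type. We apply Lemma \ref{lem:local}, with the standard grading of $k[X]$, and then \eqref{eq:basechange}. It follows that all ${}^eH_d(G_e,M^e)$ lie in $\add N$, for the graded $B$-module
\[
N=\bigoplus_{i\le e_0}{}^iH_d(G_i,B).
\]
Shift ${}^eH_d(G_e,M^e)$ so that its lowest piece is in degree zero. We use Lemma \ref{lem:lowest} and the additive functor
\[
M\longmapsto\bigl(M_0;\ \ker(M_0\to M_{\eta_1}),\dots,\ker(M_0\to M_{\eta_n})\bigr)
\]
from graded $B$-modules to systems over $A$. By Lemma \ref{lem:T}, we find that the systems $(T^e;T^e_1,\dots,T^e_n)$ form a sequence of finite type. Let $\chi\in A[s]$ be the polynomial of Lemma \ref{lem:CH}.

Identify $\varphi\in\kappa\otimes Y'^*$ with the polynomial $t\mapsto\varphi((v_1-tv_2)^r)$. Then $\bar T=\kappa\otimes Y'^*$ becomes the space of polynomials of degree $\le r$. Let $\bar T_i$ be the hyperplane of those which vanish at $t_i$. Since $n-4=r-1$, the space $\bar T'_j$ is the line spanned by $(t-t_j)\prod_{i\ge5}(t-t_i)$. Evaluating at $t_3$ and $t_4$, we see that in this system $u\leadsto u'$ holds if and only if $u'=\tau u$, where
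\[
\tau=\frac{(t_3-t_1)(t_4-t_2)}{(t_3-t_2)(t_4-t_1)}.
\]

We claim that $T^e$ has a chain whose first term is nonzero modulo $\mfr$. Consider the system $F=A\otimes Y'^*$ with $F_i=\{\varphi\mid\varphi(g_i)=0\}$. Any $r+1$ of the functionals $\varphi\mapsto\varphi(g_i)$ form a basis of the dual of $F$, since this holds modulo $\mfr$. So $F'_1,\dots,F'_4$ are free of rank one, and any two of them are complementary in $F_5\cap\dots\cap F_n$. Hence, given $u\in F_1'$, the elements $w$ and $u'$ in the definition of $u\leadsto u'$ exist and are unique. All $F_i$ are stable under $L_{e-1}$, so $w$ and $u'$ depend equivariantly on $u$. By Lemma \ref{lem:free}, $F'_1$ has an $L_{e-1}$-invariant generator $u_0$. The chain starting at $u_0$ and its auxiliary elements $w$ are then invariant. By the first inclusion of Proposition \ref{prop:sandwich}, it is a chain in $T^e$. This proves the claim.

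By the choice of $\chi$, the element $u_0$ starts a chain in $T^e$ with
\[
\sum_j\chi_j^{q/p}u_j=0\quad\text{in }A\otimes Y'^*.
\]
By the second inclusion of Proposition \ref{prop:sandwich}, this chain reduces to a chain in $\bar T$. So $\bar u_j=\tau^j\bar u_0$, and therefore $\sum_j\bar\chi_j^{q/p}\tau^j=0$. This says that $\tau^{1/p^{e-1}}$ is a root of the monic polynomial $\bar\chi\in\kappa[s]$, for every $e\ge2$. These elements are distinct, because $\tau$ is transcendental over $k$. This is a contradiction. \qed

\section{Proofs of the main results}\label{sec:proofs}
We will use the following two results.
\begin{enumerate}
\item[(a)] \cite[Proposition 3.1.6]{SVdB} Let $R'\subset R$ be connected finitely generated graded $k$-algebras in characteristic $p$, with $R'$ an $R'$-module summand of $R$. If $R$ has FFRT, then so does $R'$.
\item[(b)] \cite[Theorem 1.4]{RSV2} For $\dim V=2$ and $n\ge4$, the ring $k[V^{\oplus n}]^{\SL(V)}$ has FFRT in characteristic zero.
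\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Let $Z^\circ\subset Z^{\oplus m}$ be the set of tuples which generate $\End(V)$ and, if $r=2$, also generate $\End(V^*)$. By Burnside's theorem, a tuple outside $Z^\circ$ has a proper nonzero invariant subspace in one of the factors. So the complement has codimension at least $m-1\ge\dim X+4$.

In every characteristic, $Z^\circ$ is the preimage of an open subset of $\Spec k[Z^{\oplus m}]^G$, and it is a principal $G$-bundle over that subset \cite{Artin,Procesi}. Hence $W^\circ=X\times Z^\circ$ is a principal $G$-bundle over an open subset of $\Spec k[W]^G$. For $p\ge67$, Proposition \ref{prop:homology} with $d=r-1$ and Theorem \ref{thm:infinite} now show that $k[W]^G$ does not have FFRT.

In characteristic zero, this principal bundle spreads out over a model of $k[W]^G$. We may assume that the primes below $67$ are invertible in the base. The same argument then applies to every reduction.
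\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) In characteristic zero, FFRT passes from $R$ to $R^D$ when $D$ is a torus or a finite group acting by graded automorphisms. Indeed, the action extends to a model over a base in which the order of the finite group is invertible. Invariants then commute with base change and are direct summands, so (a) applies. FFRT also passes to polynomial extensions, and by Lemma \ref{lem:local} it does not depend on the choice of a positive grading.

The identity component of $G$ is a torus, or a quotient of the product of $\SL_2$ with a torus. So we may assume that $G=\SL(V)$ with $\dim V=2$, and that $W=\bigoplus_i\Sym^{a_i}V$ with all $a_i\ge1$. Let $D_a\subset\mathbb G_m^a$ be the kernel of the product map. Multiplication $V^{\oplus a}\to\Sym^aV$ gives the classical $G$-equivariant identification
\[
k[\Sym^aV]=\bigl(k[V^{\oplus a}]^{D_a}\bigr)^{\mathfrak S_a}.
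\]
Thus $k[W]^G$ is obtained from $k[V^{\oplus n}]^G$, with $n=\sum_ia_i$, by taking invariants under a torus and then under a finite group. The latter ring is a polynomial ring if $n\le3$, and it has FFRT by (b) if $n\ge4$.

(2) The group $G$ has a connected semisimple subgroup $G'$ of type $A_1\times A_1$ or $A_2$. Indeed, any two simple roots give a subgroup of rank two, and the groups of types $B_2$ and $G_2$ contain subgroups of type $A_1\times A_1$. The adjoint quotient of $G'$ is one of the groups in \eqref{eq:table}. So Theorem \ref{thm:explicit} gives a representation $W'$ of $G'$ such that $k[W']^{G'}$ strongly fails FFRT.

As $G/G'$ is affine, it is isomorphic to a closed orbit $Gx$ in some representation $W_1$ of $G$, where $x$ has stabilizer $G'$. Choose a representation $W_2$ of $G$ whose restriction to $G'$ contains $W'$, and put $W_G=W_1\oplus W_2$.

Let $W$ contain $W_G$. The slice representation $N=W/\operatorname{Lie}(G)x$ of $G'$ has $W'$ as a direct summand. Hence $k[W']^{G'}$ is a graded algebra retract of $k[N]^{G'}$. By Luna's slice theorem \cite{Luna}, an open neighbourhood of the vertex of $\Spec k[N]^{G'}$ has an \'etale map to $\Spec k[W]^G$.

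Choose models of the three rings over a common base, over which the retraction and the \'etale map are defined, and such that no reduction of $k[W']^{G'}$ has FFRT. Suppose that some reduction of $k[W]^G$ has FFRT. Frobenius pushforward commutes with \'etale pullback. So by Lemma \ref{lem:local}, the corresponding reduction of $k[N]^{G'}$ has FFRT. By (a), so does the corresponding reduction of $k[W']^{G'}$. This is a contradiction, and $k[W]^G$ strongly fails FFRT.
\end{proof}

\end{document}
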